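# Spin-glass order and 1/f^α noise in random-sign Heisenberg chains of large spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of the nearest-neighbor quantum Heisenberg chain whose bonds are independently ferromagnetic or antiferromagnetic. For every nontrivial proportion of the two signs, every bounded ratio of coupling strengths and every sufficiently large fixed spin $S$, we prove that SU(2) symmetry is spontaneously broken, with ordered moment $S-O(1)$ at most sites. This is the spin-glass order predicted by Fava, Jacobsen and Nahum. We also prove that a local probe measures noise at least as singular as $1/f^\alpha$, in an integrated sense, with $\alpha$ arbitrarily close to $2/3$. The proof pins the spins and then releases them. A correlation inequality bounds the effect of each release, which turns spin-wave scaling into an induction over all length scales.

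## I. Introduction

Chains with random ferromagnetic (F) and antiferromagnetic (AF) bonds are a minimal model of the surface spins thought to cause flux noise in SQUIDs. The real-space renormalization group (RSRG) describes them through growing effective spins [1]. Agarwal, Demler and Martin [2] extended it to dynamics and found $1/\omega^\alpha$ noise for spin 1/2, with $1/2<\alpha<1$ and, at zero temperature, $\alpha=1-1/(2z)$. The RSRG is not exact at these fixed points, and it has suggested a ground state without long-range order [3].

Fava, Jacobsen and Nahum [4] argued instead, from spin-wave theory and numerics, that the ground state has spin-glass order, at least for large $S$. Their exponent $z=3/2$, known for the classical chain [5], corresponds to $\alpha=2/3$. Monte Carlo work on spin 1/2 finds larger effective values of $z$ [6]. To our knowledge, neither the order nor the noise has been proved for any finite $S$. Reflection positivity [7] and its perturbative extension [8] do not apply. Unlike the known one-dimensional examples of continuous symmetry breaking, the chain has no magnetization density and is not frustration-free [9]. It also contains arbitrarily long AF segments, in which the spin-wave expansion fails at every fixed $S$.

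Here we prove the order and a lower bound on the noise. Let

$$H=\sum_{x=-L}^{L-1}J_x\,\vec S_x\cdot\vec S_{x+1},\qquad 1\le |J_x|\le e^D .$$

The magnitudes are arbitrary, so the $1/|J|$ distribution of Ref. [2] is included. The signs are independent, and AF with probability $p_{\rm AF}\in(0,1)$. Put $\varepsilon_0=1$ and $\varepsilon_{x+1}=-\mathrm{sgn}(J_x)\varepsilon_x$. To select a direction, replace the two end spins by the vectors $\varepsilon_{\pm L}S\hat z$. The noise $N_x$ seen by a transverse point probe, and its low-frequency weight, are defined by

$$\langle S^1_x(\tau)S^1_x\rangle=\int e^{-\omega\tau}N_x(\omega)\,d\omega,\qquad \Phi_x(\omega)=\int\frac{\omega}{\omega+\omega'}N_x(\omega')\,d\omega' .$$

**Theorem.** *Fix $D$, $p_{\rm AF}$ and $\eta>0$. There are constants $C,S_0$ and a stationary set of good sites, determined by the signs and of density at least $1-\eta$, with the following properties for $S\ge S_0$. For every good $x$ and $L>|x|$,*

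$$\varepsilon_x\langle S^z_x\rangle\ge S-C. \tag{1}$$

*Almost surely, for every good $x$ and all sufficiently small $\omega$,*

$$\liminf_{L\to\infty}\Phi_x(\omega)\ge\omega^{1/3+\eta}. \tag{2}$$

Thus a power-law spectrum must have $\alpha\ge 2/3-\eta$. Equation (1) also gives spontaneous order in the chain with free ends. We will see that $\varepsilon_x\langle S_x^z\rangle\ge0$ at every site, and freezing the ends costs bounded energy. By the variational principle, a field $-h\sum\varepsilon_xS^z_x$ therefore induces a mean moment of at least $(1-\eta)(S-C)$ as $L\to\infty$, for every $h>0$.

Several tools come from the recent proof of ferromagnetism in $d\ge3$ [10]: induction on pins, the stable polynomial of a pinned loop model, and a determinant identity. What we add is a bound on the effect of releasing a pin (Sec. II), and a way of applying it that crosses the rare regions at a controlled cost (Sec. III). Section IV derives the noise.

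## II. Loops and pins

Set $M=2S$ and $\delta=M^{-1/4}$. Constants $c,C>0$ depend only on $D$ and on a length $\ell_0$ fixed in Sec. III A. We take $M$ large compared with them.

### A. The representation

We use the standard loop representation [11]. Measure imaginary time in units of $1/(10Me^D)$. The inverse temperature is an integer $N$, sent to infinity at fixed $L$.

Each site carries $M$ lines around the time circle, directed upward if $\varepsilon_x=1$ and downward otherwise. Each pair of lines at neighboring sites carries Poisson *links*, at a rate between $e^{-D}/(20M)$ and $1/(20M)$. A link exchanges the continuations of the two directed lines. Just before and just after each integer time, the lines at each site are permuted uniformly, which projects onto spin $S$. Each loop has weight two, for the values *up* and *down* of $\varepsilon_xs^z$.

A *slot* is a line at an integer time. A *cluster* consists of the $M$ slots at one site and time, and a *column* of all slots at one site. A *pin* forces its loop to be up, so a configuration has weight $2^{\#\text{loops without pins}}$.

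The end columns are pinned at all multiples of $1/m$, and we count these points as slots. Our bounds are uniform in $m$, and $m\to\infty$ freezes the end spins. Since unpinned loops have fair colors, $\varepsilon_x\langle S^z_x\rangle\ge0$.

A *profile* pins each interior slot $a$ independently with probability $p_a$, before the loop weight is applied. The physical chain has $p=0$. A profile is *stationary* if $p$ depends only on the column. A *wall* is a fully pinned column.

Let $\sigma a$ be the next pin along the loop after the pin $a$, and put $\sigma a=a$ if $a$ is not pinned. The path from a pin to the next is a *strand*. The matrix

$$K(a,b)=\Pr(\sigma a=b)$$

is doubly stochastic. Sets or functions as arguments of a matrix denote the corresponding sums. A stationary law is invariant under reflecting time and reversing all strands.

Appendix A shows that, for every profile and every real function $\psi$,

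$$\mathcal N_{ab}(\psi):=-\mathrm{Cov}\big(\psi(\sigma a),\psi(\sigma b)\big)\ge0\qquad(a\ne b). \tag{3}$$

Because $\sum_a\psi(\sigma a)$ is constant, $\sum_{a\ne b}\mathcal N_{ab}(\psi)=\mathrm{Var}\,\psi(\sigma b)$.

### B. Releasing one pin

Fix a slot $y$. Let $K^y$ and $K^0$ be the matrices for $p_y=1$ and $p_y=0$, and put $k=k_y=K^y(y,y)$. Call $y$ *safe* if $k\le\delta^2$.

Releasing $y$ multiplies the weight by $1+1_{\sigma y=y}$ and joins the two strands at $y$. Hence, for $a,b\ne y$,

$$K^0(a,b)=K^y(a,b)+\frac{K^y(a,y)K^y(y,b)+\Delta_y(a,b)}{1+k}, \tag{4}$$

where, with covariances taken at $p_y=1$,

$$\Delta_y(a,b)=\mathrm{Cov}(1_{\sigma a=b},1_{\sigma y=y})+\mathrm{Cov}(1_{\sigma a=y},1_{\sigma y=b}).$$

If $\psi(y)=0$, then $-\Delta_y(a,\psi)/2$ is the polarization of the nonnegative form $\mathcal N_{ay}$, evaluated on $\psi$ and $1_y$. Since $\mathcal N_{ay}(1_y)=kK^y(a,y)$, Cauchy–Schwarz gives

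$$|\Delta_y(a,\psi)|\le2\big[k\,K^y(a,y)\,\mathcal N_{ay}(\psi)\big]^{1/2}. \tag{5}$$

A second application, now in $a$, gives our basic inequality. For $\phi(y)=\psi(y)=0$,

$$|\Delta_y(\phi,\psi)|\le2\big[k\,K^y(\phi^2,y)\,K^y(y,\psi^2)\big]^{1/2}. \tag{6}$$

Taking $\psi=1_b$ in (5) yields $|\Delta_y(a,b)|^2\le4kK^y(a,b)K^y(a,y)K^y(y,b)$. This has two consequences. First, (6) holds with 4 in place of 2 if the terms $a=b$ are omitted. Second, by (4) and the arithmetic–geometric mean inequality, a safe $y$ satisfies

$$K^0(a,b)\ge\tfrac12K^y(a,y)K^y(y,b). \tag{7}$$

For general $p=p_y$ we have $K=qK^y+(1-q)K^0$, with $q=p/[1+k(1-p)]$. Also $p\,\partial_pq=\theta q$, with $1\le\theta\le1+kp$. Writing $s=-\ln p$, we obtain for $a,b\neq y$

$$\partial_sK(a,b)=\frac{\theta q}{1+k}\big[K^y(a,y)K^y(y,b)+\Delta_y(a,b)\big],\qquad \partial_sK(y,b)=-\theta K(y,b), \tag{8}$$

and likewise $\partial_sK(a,y)=-\theta K(a,y)$.

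### C. Green functions

For a set $W$ of interior slots with $p>0$, put $G=\sum_{n\ge0}(K|_W)^n$. The sum converges because strands can reach the end columns. For real $\mu$ on $W$, let $u=G\mu$ and $u^*=G^T\mu$, extended by zero. Double stochasticity gives

$$F(\mu):=\langle\mu,G\mu\rangle=\tfrac12\sum_{a,b}K(a,b)[u(a)-u(b)]^2,$$

and the same identity with $u^*$. Thus $\sqrt F$ is a norm. For $\mu\ge0$ it increases with $W$.

Let $y\in W$ be safe, with $\mu(y)=0$. In $\partial_sF=\langle u^*,(\partial_sK)u\rangle$ we may subtract the constants $u^*(y)$ and $u(y)$. The product term of (8) then vanishes, because $u$ is harmonic at $y$. By (6),

$$|p_y\partial_{p_y}F|\le\delta q\,(d_y+d_y^*),\qquad d_y=\sum_bK^y(y,b)[u(b)-u(y)]^2, \tag{9}$$

where $d_y^*$ uses $u^*$ and the transposed matrix. Summing over any set of such slots gives

$$\sum_y|p_y\partial_{p_y}F|\le4\delta F. \tag{10}$$

We need another bound at small $p_y$. Harmonicity means that replacing $u(y)$ by any $u(a)$ can only increase $d_y$. Equation (7) therefore implies, for $p_y\le1/2$ and any set $B\not\ni y$,

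$$K^y(B,y)\,d_y\le4\sum_{a\in B}\sum_bK(a,b)[u(a)-u(b)]^2. \tag{11}$$

The transposed bound holds for $d_y^*$. Taking all other slots as $B$ gives $d_y+d_y^*\le CF$.

Now raise $p$ from 0 to 1 on $n$ slots that stay safe, adding them to $W$. Their effect on $F$ is $O(p)$ as $p\to0$. Use (9) and (11) up to $p=1/(2n)$, and (10) thereafter. This gives

$$F_{\rm before}\le(2n)^{C\delta}F_{\rm after}. \tag{12}$$

### D. From escape to polarization

Pin a cluster $X$ completely. Let $F_X=F(\mu_0)$ with $W=X$, where $\mu_0$ is the uniform probability on $X$. Then $F_X=1/[M(1-\kappa)]$, with $\kappa=K(X,X)/M$. We claim that after any subset $X_0\subset X$ is released,

$$\Pr(y\text{ is down})\le F_X\qquad(y\in X_0). \tag{13}$$

Indeed, a down set $A\subset X_0$ of size $n$ has relative weight

$$\Pr(\sigma A=A)=\pi_n\Big/\binom Mn,\qquad \pi_n=\Pr(\sigma A\subset X),$$

where the probabilities refer to the law with $X$ pinned. Here we used the uniform permutations on both sides of $X$. Negative association (Appendix A) gives $\pi_{n+1}\le\kappa\pi_n$.

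The probabilities of $n+1$ and $n$ down slots thus have ratio at most $\kappa|X_0|/M$. The mean number of down slots is then at most $|X_0|F_X$, which proves (13). Since the down probability equals $k_y/(1+k_y)$, we also have $k_y\le2F_X$ when $F_X\le1/2$.

### E. A priori bounds

Appendix B proves three facts for stationary profiles and interior slots $a$. Distance means the larger of the separations in space and time.

- **(B1)** The probability that $\sigma a$ is farther than $t$ from $a$ is at most $Ct^{-1/2}$.
- **(B2)** A strand moves $n$ sites before it next meets an integer time with probability at most $e^{-n}$.
- **(B3)** With probability at least $c$, a strand meets no link before that time. With probability at least $c$, it meets exactly one, leading to a prescribed neighboring site.

## III. Induction over length scales

### A. Good and bad intervals

Let $h_w-h_{w-1}=\varepsilon_w$. For an interval $[w_1,w_2]$, summation by parts gives

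$$V:=\min_\lambda\sum_{w_1\le w<w_2}(h_w-\lambda)^2=\max_{\xi}\frac{|\sum\varepsilon_w\xi_w|^2}{\|\nabla\xi\|_2^2}, \tag{14}$$

where $\xi$ vanishes at both ends. A sum of this kind also sets the spin-wave frequency in Ref. [4].

For an interval of large length $\ell$ and fixed $0<\zeta<1$,

$$\Pr(V<\ell^{2-\zeta})\le2^{-\lfloor\ell^{\zeta/3}\rfloor}. \tag{15}$$

To see this, take $\lfloor\ell^{\zeta/3}\rfloor$ blocks of length about $\ell^{1-\zeta/3}$ with disjoint bonds. Their values of $V$ are independent and bound the total from below. By the invariance principle, each exceeds $\ell^{2-\zeta}$ with probability at least 1/2.

We define *bad* intervals by induction on length. To cut $[x,w]$ from its right end, put $w_0=w$. Let $w_{i+1}$ be the largest site of $(x,w_i)$ for which $[w_{i+1},w_i]$ is bad. If there is none, put $w_{i+1}=x$ and stop. The *weight* of the cutting is $\prod_i(1+w_i-w_{i+1})$. Cutting from the left end is symmetric.

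An interval of length $\ell$ is bad if either

- $\ell\ge\ell_0$ and $V<\ell^{3/2}$, or
- one of its two weights exceeds $(1+\ell)^4$.

Otherwise it is good. This depends only on the signs of its own bonds. A site is good if all intervals ending at it are good.

Let $\gamma=\min(\eta,1/5)$. For large $\ell_0$, an interval is bad with probability at most $\gamma(1+\ell)^{-4}$. By (15), the first alternative contributes at most half of this. In the second, all pieces but the last are shorter bad intervals with disjoint bonds. Their lengths determine their positions and satisfy $\prod(1+\ell_i)>(1+\ell)^3$, so there are at least two. By induction, this alternative has probability at most

$$2(1+\ell)^{-6}\sum_{n\ge2}\Big[\gamma\sum_{j\ge1}(1+j)^{-2}\Big]^n\le\frac\gamma2(1+\ell)^{-4}.$$

Summing over $\ell$ shows that good sites have density at least $1-\eta$.

### B. The inductive statement

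**Proposition.** *Let $x'$ be a wall at distance $r$ from an interior site $x$. Suppose that the intervals from $x$ to all sites strictly between $x$ and $x'$ are good, and that the profile is stationary outside column $x$. Then:*

*(i) for every profile on column $x$, all its slots have $k\le C/M$;*

*(ii) if $x$ is a wall, a strand from it ends in another column with probability at least $cr^{-9/8}$.*

Taking $x'=L$ and $p=0$ in (i) proves Eq. (1), since $\varepsilon_x\langle S^z_x\rangle=S-M\Pr(\text{down})$.

We prove the Proposition by induction on $r$, for both directions at once. Say $x'>x$, and first make $x$ a wall. Let $W$ consist of the slots with $p>0$ in columns $x,\dots,x'-1$. For $\omega\in(2\pi/N)\mathbb Z$ with $|\omega|\le\pi$, let $e_\omega=e^{i\omega\tau}$ on column $x$, and put

$$g(\omega)=\mathrm{Re}\,\langle e_\omega,Ge_\omega\rangle/(MN).$$

This is a normalized sum of two values of $F$. We bound it by pinning a strip next to $x$.

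### C. The cost of pinning a strip

For $\rho<r$, turning all columns of $(x,x+\rho]$ into walls changes $g$, in either direction, by a factor of at most

$$(1+\rho)^{C\delta\ln M}. \tag{16}$$

To prove this, give each $w\in(x,x+\rho]$ as *parent* the first point $w_1$ in the cutting of $[x,w]$ from $w$. Set $r_w=w-w_1<r$. The intervals from $w$ to the sites strictly between $w_1$ and $w$ are good. So the Proposition applies to $w$ as soon as its parent is a wall, and the slots of $w$ are then safe.

Since $[x,w]$ is good, the sum of $\ln(1+r_{w'})$ over $w$ and its ancestors other than $x$ is at most $4\ln(1+\rho)$.

Put $t_w=Cr_w^{12}$ and $\bar p_w=1/(Mt_w^3)$. For $y$ in column $w$, let $B_y$ contain the slots of other columns within distance $2t_w$ of $y$. Appendix C deduces from the Proposition for $w$ that

$$K^y(y,B_y),\ K^y(B_y,y)\ge\tfrac12\qquad\text{when }p_w\le\bar p_w. \tag{17}$$

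We now raise the columns in parallel, in an auxiliary time. Column $w$ starts when its parent has finished. Its scheduled density grows linearly from 0 to $\bar p_w$ in unit time, and then exponentially at unit rate until it reaches 1. Its actual density is the larger of the scheduled and initial values. Column $w$ takes time at most $C\ln M\ln(1+r_w)$, so the whole strip takes at most $C\ln M\ln(1+\rho)$.

By (10), all columns in the exponential stage together change $\ln F$ at rate at most $4\delta$. For the linear stage, use (9), (11) and (17). For a fixed slot $a$ in column $w_a$,

$$\sum_{y:\,a\in B_y}\bar p_{w(y)}\le\sum_{w:\,|w-w_a|\le2t_w}\frac5{t_w^2}\le C.$$

These columns therefore contribute a rate of at most $C\delta$. Integration proves (16).

### D. Spin waves in a pinned strip

Consider a strip of walls in $W$ that contains $x$ and has width at most $2\rho$. Write $u=Ge_\omega=u_we^{i\omega\tau}$, so that $g=\mathrm{Re}\,u_x$. The energy formula for $F$ and (B3) give

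$$\omega^2\sum_w|u_w|^2+\|\nabla u\|^2\le Cg. \tag{18}$$

The gradient may include a step to an adjacent wall outside $W$, where $u=0$.

Call a strand *short* if it meets an integer time without leaving the strip. A short strand from $w$ to $w'$ has time displacement $(\varepsilon_w+\varepsilon_{w'})/2$. Its probability $\kappa_{ww'}$ is symmetric, by time reflection. By (B2), it decays exponentially in $|w-w'|$, and $1-\sum_{w'}\kappa_{ww'}$ decays exponentially in the distance from $w$ to the ends.

Test $(1-K)u=e_\omega$ against $\phi_we^{-i\omega\tau}$, where $\phi$ vanishes at the ends. By Cauchy–Schwarz, the strands that are not short contribute $O(\|\nabla\phi\|\sqrt g)$. With $\chi_{ww'}=e^{i\omega(\varepsilon_w+\varepsilon_{w'})/2}$, the short ones contribute

$$\tfrac12\sum\kappa_{ww'}\chi_{ww'}(\phi_w-\phi_{w'})(u_w-u_{w'})+\sum\kappa_{ww'}(1-\chi_{ww'})\phi_wu_w .$$

The first sum is $O(\|\nabla\phi\|\sqrt g)$ by (18). For $\xi=\phi u$, symmetry of $\kappa$ shows that the second is

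$$-i\omega\sum\varepsilon_w\xi_w+O\big(|\omega|\,\|\nabla\xi\|_1+\omega^2\|\xi\|_1\big).$$

Hence, if $|\omega|\rho\le1$,

$$\Big|\phi_x+i\omega\sum_w\varepsilon_w\phi_wu_w\Big|\le C\|\nabla\phi\|\sqrt g+C|\omega|\sqrt\rho\,\|\nabla(\phi u)\|. \tag{19}$$

The constants in (18) and (19) depend only on $D$.

Take the strip $[x,x+\rho]$, with $\rho\ge\ell_0$ and $V\ge\rho^{3/2}$. Let $\phi$ maximize (14), with $\|\nabla\phi\|=1$. Then $\|\nabla(\phi(u-u_x))\|\le C\sqrt{\rho g}$. If this bound is below $|u_x|/2$, then (14) and (19) give $|\omega|\sqrt V|u_x|\le C\sqrt g$, provided $\ell_0$ is large. In either case,

$$g\ge c\,|u_x|^2\min(1/\rho,\ \omega^2V). \tag{20}$$

Choose $\rho=\lceil|\omega|^{-4/5}\rceil$ and recall that $g\le|u_x|$. There are three cases.

- If $\ell_0\le\rho<r$, then (20) gives $g\le C\rho$ once the strip is pinned.
- If $\rho<\ell_0$, then (18) for the single wall $x$ gives $g\le C$.
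- If $\rho\ge r$ or $\omega=0$, pin all columns up to $x'$. Since $u_{x'}=0$, Eq. (18) gives $g\le Cr$.

For large $M$ the exponent in (16) is below 1/8. So, before the strip is pinned,

$$g(\omega)\le C\min\big(r^{9/8},|\omega|^{-9/10}\big). \tag{21}$$

This constant does not depend on those in the induction hypothesis. The escape probability in (ii) is at least $1/g(0)$, by monotonicity in $W$. This proves (ii).

### E. Releasing the last wall

Let $K_\infty$ be the matrix when $x$ is a wall. Let $\|\cdot\|_\infty$ denote the norm $\sqrt F$ with $W$ equal to column $x$, and put $P_\infty=(1+K_\infty|_W)/2$. By (B3), the Fourier multiplier of $P_\infty$ has modulus at most $e^{-c\omega^2}$. Thus (21) gives, for $n\le N$ and large $N$,

$$\|\mu_0P_\infty^n\|_\infty^2\le\frac1{MN}\sum_\omega e^{-cn\omega^2}g(\omega)\le\frac CM(1+n)^{-1/20}. \tag{22}$$

It suffices to prove (i) for deterministic pin sets $U$ in column $x$, since other profiles are mixtures of these. We use downward induction on $U$. Let $y\notin U$, and let $X$ be its cluster. We may assume safety for all pin sets containing $U\cup X$. By Sec. II D, it remains to show $F_X\le C/M$.

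Put $T_0=0$ and $T_j=M^{3^j}$ for $j\ge1$. Let $I_j$ be the part of column $x$ within time $T_j$ of $X$. Define $K_j$, $P_j$ and $\|\cdot\|_j$ using the pins $U\cup I_j$ and $W=I_j$. Stop at the first $J$ for which $I_J$ is the whole column. For $\mu\ge0$ on $I_j$, monotonicity and (12) give

$$\|\mu\|_j\le T_{j+1}^{C\delta}\|\mu\|_{j+1}. \tag{23}$$

Appendix D shows that, for $j\ge1$ and $a\in I_j$ within time $T_j/2$ of $X$,

$$\sum_b|K_j(a,b)-K_\infty(a,b)|\le CT_j^{-1/7}. \tag{24}$$

Set $n_j=\lceil T_j^{1/50}\rceil$ and $\mu_j=\mu_{j-1}P_j^{n_j}$. These measures are constant on clusters and have mass at most one, so their entries are at most $1/M$.

Starting in $I_{j-1}$, the chains $P_j$ and $P_\infty$ can be coupled for $n_j$ steps with failure probability at most $Cn_jT_j^{-1/7}$. This follows from (24), and from (B1) applied to jumps longer than $T_j/(4n_j)$.

Put $v=\sum_{i<n_{j+1}}\mu_jP_{j+1}^i$. Then $\mu_j-\mu_{j+1}=v(1-P_{j+1})$, so

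$$\|\mu_j-\mu_{j+1}\|_{j+1}^2=\tfrac12\langle v,\mu_j-\mu_{j+1}\rangle\le\tfrac12\langle v,\mu_j\rangle .$$

For $j\ge1$, the coupling bounds the right side by

$$\|\mu_{j-1}P_\infty^{n_j}\|_\infty^2+\frac CMn_jn_{j+1}T_j^{-1/7}\le\frac CMT_j^{-1/1000}.$$

Here we applied (22) to the translates of $\mu_0$ that make up $\mu_{j-1}$. The same bound holds for $\|\mu_J\|_J^2$, and for $j=0$ the argument gives $C/M$. Iterating (23) and the triangle inequality,

$$\sqrt{F_X}=\|\mu_0\|_0\le\frac C{\sqrt M}\Big(T_1^{C\delta}+\sum_{j\ge1}T_j^{C\delta-1/2000}\Big)\le\frac C{\sqrt M}.$$

We assumed only $k\le M^{-1/2}$ and obtained $k\le C/M$. Both inductions therefore close for large $M$. This proves the Proposition and Eq. (1).

## IV. Calculation of the noise

Let $x$ be good, and set $p=0$ in all other interior columns. Every slot of column $x$ is safe, whatever the profile on that column. Fix a small $\zeta<\eta/5$, and take $M$ so large that all exponents $C\delta$ and $C\delta\ln M$ below are less than $\zeta$. The symbol $\lesssim$ allows prefactors that depend on the sample and on $S$. We take $L$ large for each given frequency.

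### A. Response of a wall

Make $x$ a wall, let $W$ contain all pinned interior slots, and put $\rho=\lceil\omega^{-2/3}\rceil$. By (15) and the law of the iterated logarithm, almost surely for large $\rho$,

$$V([x,x+\rho])\ge\rho^{2-\zeta},\qquad V([x-\rho,x+\rho])\le\rho^{2+\zeta}.$$

Pin $[x-\rho,x+\rho]$. Equation (20) gives $|u_x|^2\le C\rho^{1+\zeta}g$. Now use (19) with the tent function that equals 1 at $x$. Since $\|\nabla(\phi u)\|\le C(\sqrt g+|u_x|/\sqrt\rho)$, Eqs. (14) and (19) give $1\le C\rho^{-1/2+\zeta}\sqrt g$.

Applying (16) on both sides of $x$, we find $g\gtrsim\rho^{1-3\zeta}$ for the single wall. There $g=\mathrm{Re}\,[1-\hat K_\infty(\omega)]^{-1}$, so

$$1-\mathrm{Re}\,\hat K_\infty(\omega)\le1/g\lesssim\omega^{2/3-2\zeta}.$$

Average over $\omega\in[C/t,2C/t]$. It follows that a strand ends off the wall, or more than time $t$ away, with probability $\lesssim t^{-2/3+2\zeta}$. For the set $I$ of slots in $T$ consecutive clusters, summing over $t\le T$ gives

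$$K_\infty(I,I^c)\lesssim T^{1/3+2\zeta}. \tag{25}$$

### B. Removing the pins

Center the sets $I_j$ in $I$, and take the first $j$ with $T_j\ge T^7$. By (24) with $U=\emptyset$, the bound (25) persists when only $I_j$ is pinned. For large $T$ we have $|I_j|\le T^{22}$.

Next lower $p=e^{-s}$ on a set of slots outside $I$. Since $K(I,I^c)=|I|-K(I,I)$, Eqs. (6) and (8) give

$$\partial_sK(I,I^c)\le\delta\sum_y[K(I,y)+K(y,I)]\le2\delta K(I,I^c).$$

For slots inside $I$, exchange the roles of $I$ and $I^c$ to get the same final bound.

First lower $p$ on $I_j\setminus I$ to $1/|I_j|$, and then to zero. The last step adds at most $2\delta$. Then lower $p$ on $I$ to $p_1=T^{-2/3+4\zeta}$. At this point $K(I,I^c)\lesssim T^{1/3+3\zeta}$, while the off-diagonal entries in the rows of $I$ sum to at least $p_1|I|/2$. Thus

$$Q(p):=\sum_{a\ne b\in I}K(a,b)\quad\text{satisfies}\quad Q(p_1)\gtrsim p_1T.$$

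Equations (6) and (8) also give $\partial_sQ\ge-(2+C\delta)Q$. So at $p_2=1/(2|I|)$,

$$Q(p_2)/p_2^2\gtrsim T^{5/3-5\zeta}. \tag{26}$$

Let $R(a,b)$ be the probability, in the physical chain, that the loop from $a$ reaches $b$ before any end pin. Pins can only lower weights, and the prior probability of no pin in $I$ is at least 1/2. Hence $K(a,b)\le2p_2^2R(a,b)$.

Inserting a raising and a lowering operator at $a$ and $b$ colors one arc between them down and the other up. The down arc must avoid the pins. Such a coloring has relative weight 1/2 on an unpinned loop and 1 on a pinned loop. For clusters $X,X'$ of column $x$ at time separation $\tau\ne0$, this gives

$$8\langle S^1_x(\tau)S^1_x\rangle\ge R(X,X')+R(X',X).$$

Pairs within one cluster contribute at most $2M^2T$ to (26). Letting $m$ and then $N$ tend to infinity, we obtain

$$\frac1T\sum_{\tau=1}^T\langle S^1_x(\tau)S^1_x\rangle\gtrsim T^{-1/3-5\zeta}.$$

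Finally, $\sum_{\tau=1}^Te^{-\omega\tau}\le2T/(1+\omega T)$, so the left side is at most $2\Phi_x(1/T)$. Since $\Phi_x$ is increasing and $5\zeta<\eta$, Eq. (2) follows.

## V. Summary and outlook

For large $S$, the random-sign chain has an ordered ground state, and its local noise carries weight at least $\omega^{1/3+\eta}$ at frequencies of order $\omega$ and below. Both effects come from the $\sqrt\ell$ imbalance between upward and downward lines. It carries strands in imaginary time, much as a layered random flow carries a tracer [13]. The exponent 2/3 is the value that the RSRG relation of Ref. [2] assigns to $z=3/2$.

We have not proved a matching upper bound on the noise. The threshold $S_0$ is not explicit and depends on $D$, $p_{\rm AF}$ and $\eta$. The case $S=1/2$ and the high-temperature regime remain open. Large $S$ enters through the cluster estimate (13), so a version of it for long ferromagnetic segments would be a natural first step toward spin 1/2.

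## Appendix A: Negative dependence

A polynomial is *stable* if it has no zero with all variables in the upper half-plane. Stability is preserved, unless the result is zero, by products, identification of variables, differentiation, real specialization and limits of bounded degree. We claim that

$$\mathbb E\prod_a(X_a+Y_{\sigma a})$$

is stable. The argument is that of Ref. [10], which does not depend on the lines running in one direction.

Approximate the links and the uniform permutations by independent Bernoulli switches, each with two incoming and two outgoing edges. Represent a pin of prior probability $p$ by a switch onto a small pinned circle. A switch has the polynomial

$$(1-t)(X_1+Y_{1'})(X_2+Y_{2'})+t(X_1+Y_{2'})(X_2+Y_{1'}),$$

which is stable by the partial symmetrization theorem of Ref. [12].

Multiply these polynomials. For each unpinned edge $e$, identify $X_e$ with $Y_e$ and take the linear coefficient. This turns $(X_a+Y_e)(X_e+Y_b)$ into $X_a+Y_b$, and a closed loop $X_e+Y_e$ into 2. The claim follows in the limit.

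Set $Y=\psi$ and differentiate in all $X$ variables except two. The result is

$$[X_a+\mathbb E\psi(\sigma a)][X_b+\mathbb E\psi(\sigma b)]-\mathcal N_{ab}(\psi).$$

If $\mathcal N_{ab}<0$, this vanishes when both brackets equal $i|\mathcal N_{ab}|^{1/2}$. That proves (3).

Alternatively, differentiate in the $Y$ variables outside a given cluster and set the rest to zero. This shows that the preimage of the cluster under $\sigma$ has a stable generating polynomial. Such a random set is negatively associated [12]: increasing events on disjoint coordinates have nonpositive covariance.

## Appendix B: The a priori bounds

**Proof of (B1).** Discretize as above. Condition on the pin set $U$ and on the loops avoiding it. The remaining switches are independent, conditioned on forming no further loop that avoids $U$. Let $\Pi$ be the permutation matrix sending each remaining edge to its successor, and let $\bar\Pi$ be its mean without that last condition.

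We use the determinant identity of Ref. [10]. Each switch changes $\Pi$ by a matrix of rank one, so every minor of $1-\Pi$ has as its mean the same minor of $1-\bar\Pi$. The principal minor on $U^c$ is the indicator of the condition. Bordering it by a row $a\in U$ and a column $b\in U$ multiplies this indicator by $1_{a=b}-1_{\sigma a=b}$. By the Schur complement formula, $\sigma a$ is distributed as the first return to $U$ of the Markov chain $\bar\Pi$.

Let $f$ equal 1 on a box of half-sides $R$ in space and $t$ in time, and fall linearly in each coordinate to zero outside the doubled box. Let $u\in[0,1]$ be the harmonic extension of $f|_U$. Then

$$\mathcal E:=\tfrac12\mathbb E\sum_{a\in U}[f(a)-f(\sigma a)]^2=\langle u,(1-\bar\Pi)u\rangle=\langle f,(1-\bar\Pi)u\rangle .$$

In the last expression, sum by parts along the lines. Motion along the lines contributes at most the total time variation of $f$, which is $O(MR)$. A switch of probability $t_e$ contributes $t_e\nabla f\,\nabla u$, with the differences taken between its two inputs and its two outputs respectively.

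Only switches between sites have $\nabla f\ne0$. For these, $\sum t_e(\nabla f)^2\le CMt/R$ and $\sum t_e(\nabla u)^2\le C\mathcal E$. Therefore $\mathcal E\le CM(R+t/R)$.

This bounds the mean number of strands from the box to the outside of the doubled box. Take $R=\sqrt t$ and divide by the number of slots of the central column in the box. Stationarity gives (B1).

**Proof of (B2) and (B3).** Condition on the pins and the on-site permutations. Adding a link changes the weight by at most a factor of two. The links therefore have conditional intensity between half and twice the bare rate, and are dominated by a Poisson process of twice that rate [14].

Within one unit time slab, the mean number of self-avoiding chains of $n$ links starting from a given line is at most $5^{-n}$. This proves (B2).

Any two given lines are free of links in the slab with probability at least $c$. Inserting one link between them, and summing over the $M$ possible partners, proves (B3).

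## Appendix C: Strands from sparse pins end nearby

Let $Y$ be a column to which the Proposition applies with distance $r$, and give it density $p=e^{-s}$. For $y\in Y$, put

$$v=K(y,Y\setminus y)/p,\qquad \bar v=K(y,Y^c)/p.$$

Then $v+\bar v=1-O(\delta^2)$, and the incoming quantities have the same values.

The definition of $\Delta_y$ gives $\sum_{a\ne y}\Delta_y(a,b)=2kK^y(y,b)\ge0$. Hence $\Delta_y(Y\setminus y,Y^c)\ge-\Delta_y(Y^c,Y^c)$. Summing (8) over the column and using (6), we get

$$\partial_s\ln\bar v\ge v-C\delta,\qquad\partial_s\ln v\le-1+v+C\delta .$$

Initially $\bar v\ge cr^{-9/8}$, and $\ln\bar v$ grows at rate at least 1/5 while $v\ge1/4$. So $v$ is at most 1/4 by $s_1=\ln(Cr^6)$, and $v\le\frac14e^{-(s-s_1)/2}$ for $s\ge s_1$.

Take an integer $t=Cr^{12}$. Let $A$ consist of $t$ consecutive clusters of $Y$, and let $B$ contain the slots outside $Y$ within distance $t$ of $A$. Put $\nu=K(A,B)/(p|A|)$. By (B1), $\nu(s_1)\ge0.6$ if the constant in $t$ is large.

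Stationarity gives $K(Y,B)\le4p|A|$. Equations (6) and (8), with Cauchy–Schwarz in $y$, then yield

$$\partial_s\nu\ge-\delta^2p-4\delta\sqrt v.$$

The integral of the right side over $s\ge s_1$ is $O(\delta)$. Thus $\nu\ge1/2$ for all $s\ge s_1$. Stationarity and time reflection give (17).

## Appendix D: Locality along a wall

Suppose that $a$ and a set $Z\not\ni a$ are pinned. Release the slots of $Z$ independently at unit rate, assuming that they stay safe. Let $Z_s$ be the set remaining at time $s$.

Fix $0\le\psi\le1$, and let $\psi^y$ be $\psi$ with its value at $y$ set to zero. By (4), releasing $y$ changes $K(a,\psi)$ by

$$-K(a,y)\psi(y)+\frac{K(a,y)K(y,\psi^y)+\Delta_y(a,\psi^y)}{1+k_y}.$$

Use (5), the triangle inequality for $\sqrt{\mathcal N_{ay}}$, and $\sum_{y\ne a}\mathcal N_{ay}(\psi)\le K(a,\psi)$. They give

$$\sum_{y\in Z_s}|\Delta_y(a,\psi^y)|\le2\delta\sqrt{K(a,Z_s)K(a,\psi)}+2\delta^2K(a,Z_s).$$

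For $\psi=1_Z$, the drift of $K(a,\psi)$ is therefore at most $4\delta K(a,Z_s)$. With $\kappa_0$ the initial value of $K(a,Z)$,

$$\mathbb E K(a,Z_s)\le\min\big(\kappa_0e^{4\delta s},\,|Z|e^{-s}\big).$$

For general $\psi$, the drift has modulus at most $2\sqrt{K(a,Z_s)}$. Suppose $\kappa_0\le T^{-1/3}$ and $|Z|\le T^4$, with $T\ge M$. Splitting the integral at $s=5\ln T$ shows that releasing all of $Z$ changes $K(a,\psi)$ by at most

$$10\,T^{10\delta-1/6}\ln T+4T^{-1/2}\le T^{-1/7}.$$

Apply this to $Z=I_{i+1}\setminus(I_i\cup U)$ with $T=T_i$, for $i=J-1,\dots,j$ in turn. At each step, (B1) and the preceding steps give

$$\kappa_0\le CT_i^{-1/2}+\sum_{l>i}T_l^{-1/7}\le T_i^{-1/3},$$

as required. Summing the changes proves (24).
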